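\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\MR}{M_{\mathcal R}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\e}{\varepsilon}

\begin{document}
\title[Dual boundedness for convex bases]{Dual boundedness and Muckenhoupt weights for maximal operators over convex bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\B$ be any family of convex sets in $\R^n$ that is invariant under translations and dilations. We prove that if the maximal operator $M_\B$ is bounded on an $s$-concave Banach function space $X$, $1<s<\infty$, then it is bounded on $X'$. For cubes this is a recent theorem of Lerner. The main step is that $M_\B$ is bounded on $L^p(w)$ exactly when $\B$ is a density basis and $w\in A_p^\B$. Thus every convex density basis is a Muckenhoupt basis.
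\end{abstract}
\maketitle

\section{Introduction}
A \emph{convex basis} is a nonempty family $\B$ of nonempty bounded open convex subsets of $\R^n$ that is invariant under translations and dilations. Its maximal operator is
$$M_\B f(x):=\sup_{x\in K\in\B}|f|_K,\qquad f_K:=\frac1{|K|}\int_Kf.$$
Cubes give the Hardy--Littlewood operator $M$, axis-parallel rectangles give the strong maximal operator $\MR$, and tubes give directional maximal operators.

Nieraeth \cite{N} conjectured, and Lerner \cite{L} proved, that if $M$ is bounded on an $s$-concave Banach function space $X$, then it is bounded on the associate space $X'$. Is this a property of cubes, or of convex averages in general? That is, does
\begin{equation}\label{dual}
M_\B:X\to X\quad\Rightarrow\quad M_\B:X'\to X'
\end{equation}
hold for every convex basis? Lerner's proof uses a stopping tree and the sharp maximal function, and so depends on the nesting of dyadic cubes. For general $\B$, two special cases of \eqref{dual} have a history of their own.

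The first is $X=L^p$, where one must pass from large $p$ to $p$ near $1$. Bounds for lacunary directions are due to Nagel, Stein and Wainger \cite{NSW}, Carbery \cite{C}, and Parcet and Rogers \cite{PR}, among others. Bateman \cite{B} stated that a planar directional maximal operator is bounded either for all $p>1$ or for no finite $p$, and Hagelstein and Stokolos \cite{HS24} deduced the same for planar convex bases. A gap in \cite{B} was found in \cite{HRS}, and the planar directional problem has since been settled in \cite{KLP}. For directions in higher dimensions see \cite{KP}.

The second is $X=L^p(w)$. Write $w\in A_p^\B$ if
$$[w]_{A_p^\B}:=\sup_{K\in\B}w_K\,\big((w^{1-p'})_K\big)^{p-1}<\infty .$$
One calls $\B$ a \emph{Muckenhoupt basis} if this condition implies that $M_\B$ is bounded on $L^p(w)$, for all $1<p<\infty$. This property has been established for particular bases: cubes \cite{M}, rectangles, and the C\'ordoba--Zygmund basis \cite{F}. Weighted bounds for lacunary directions are in \cite{ADP}. The general criteria of Jawerth \cite{J}, P\'erez \cite{P}, and Hagelstein, Luque and Parissis \cite{HLP} require a weighted maximal or Tauberian inequality as a hypothesis.

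We prove \eqref{dual} in every dimension, with no further assumption on $\B$.

\begin{theorem}\label{main}
Let $\B$ be a convex basis and let $X$ be an $s$-concave Banach function space over $\R^n$, $1<s<\infty$. If $M_\B$ is bounded on $X$, then it is bounded on $X'$.
\end{theorem}

The proof rests on a description of all weights. Recall that $\B$ is a \emph{density basis} if it differentiates characteristic functions. For convex bases this holds if and only if $M_\B$ is bounded on $L^r$ for some $r<\infty$ \cite{BF,HS09}.

\begin{theorem}\label{weights}
Let $\B$ be a convex basis, $w$ a weight and $1<p<\infty$. Then $M_\B$ is bounded on $L^p(w)$ if and only if $\B$ is a density basis and $w\in A_p^\B$. The norm is bounded in terms of $\B$, $p$ and $[w]_{A_p^\B}$.
\end{theorem}

\begin{cor}
A convex basis is a Muckenhoupt basis if and only if it is a density basis.
\end{cor}

The heart of the matter is the inequality $w(\bigcup K)\le C|\bigcup K|$ for families of sets with $w_K\le1$. The weight might concentrate on small parts of the sets $K$ that are nearly disjoint, while the sets themselves overlap heavily. We exclude this first for dyadic rectangles, by a martingale argument carried out inside each rectangle. We then pass to general convex sets by induction on an order of lacunarity. The Fourier decomposition used for this follows Parcet and Rogers \cite{PR}. Its pieces need not be bounded on $L^p(w)$, since $w$ is controlled only on the sets of $\B$. We therefore use them only on unweighted spaces, to count the sets on which $w$ can misbehave.

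Section 2 collects the preliminaries and Section 3 contains the dyadic estimate. Theorems \ref{weights} and \ref{main} are proved in Sections 4 and 5, and Section 6 gives applications. The Appendix shows that a bounded maximal operator has finite order.

\section{Preliminaries}
\subsection{Banach function spaces}
As in \cite{L}, a Banach function space has the ideal, Fatou and saturation properties, so $X''=X$. It is $s$-concave if
$$\Big(\sum\|h_k\|_X^s\Big)^{1/s}\le C_s\Big\|\Big(\sum|h_k|^s\Big)^{1/s}\Big\|_X.$$
For a nonnegative random function $G$ we then have
\begin{equation}\label{conc}
\|\Ex G\|_X\le\Ex\|G\|_X\le C_s\|(\Ex G^s)^{1/s}\|_X .
\end{equation}
The first inequality follows from $X''=X$. The second is immediate if $G$ takes finitely many values. In general, condition on increasing finite $\sigma$-algebras and use Jensen's inequality and the Fatou property.

\subsection{Ellipsoids and cones}
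A \emph{form} is an inner product $q$ on $\R^n$. Put $|\xi|_q=q(\xi,\xi)^{1/2}$, and let $\E_q$ be the open ellipsoid with support function $|\cdot|_q$. A \emph{cone} is a set $\C$ of forms, possibly empty, closed under sums and positive multiples. Its \emph{bodies} are the sets $x+\E_q$, $q\in\C$, and they define $M_\C$ and $A_p^\C$. We call $\C$ \emph{compact} if its forms of trace one make up a compact set. In that case $M_\C$ is at most a multiple of $M$.

\begin{lemma}\label{cone}
For every convex basis $\B$ there is a cone $\C$ such that $M_\B f\le CM_\C f\le CM_\B^{n^2}f$ and $A_p^\B\subset A_p^\C$, with control of the constants.
\end{lemma}

\begin{proof}
By John's theorem, each $K\in\B$ satisfies $x+\E_q\subset K\subset x+n\E_q$ for some $x$ and $q$. Let $\C$ be generated by these forms. By Carath\'eodory's theorem, every element of $\C$ is a sum of $n^2$ of them.

Let $P_q$ be convolution with the Gaussian of covariance $q$. Then $P_{q+q'}=P_qP_{q'}$, and $|f|_K\le CP_q|f|$ on $K=x+\E_q$. For a generator $q$, $P_q$ is dominated by the maximal operator over the translates and dilates of $\E_q$. That operator is at most $CM_\B$, and it is bounded on $L^p(w)$ for $w\in A_p^\B$ by Muckenhoupt's theorem. Both claims follow.
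\end{proof}

A linear map turns the translates and dilates of one body into balls. So for $w\in A_p^\C$ the classical facts hold uniformly over all bodies $K$. Namely, $w(tK)\le Ct^{np}w(K)$ for $t\ge1$, where $tK$ is the concentric dilate, and both $w$ and $w^{1-p'}$ satisfy a reverse H\"older inequality with some exponent $1+\delta$. In particular $w^{1+\delta}\in A_p^\C$.

\subsection{The order of a cone}
Put $\e_0=1/(2n^2)$. For nonzero $\zeta,\eta\in\R^n$ define the cone
$$S(\zeta,\eta):=\{q:\ |\zeta|_q\le|\eta|_q\le2|\zeta|_q,\ \ q(\zeta,\eta)\ge\e_0|\zeta|_q^2\}.$$
The empty cone has order $0$. A compact cone $\C$ has order at most $L+1$ if one of the following holds.
\begin{enumerate}
\item[(a)] $\C$ is a union of at most $3n^3$ compact cones of order at most $L$.
\item[(b)] There is a basis $\zeta_1,\dots,\zeta_n$ of $\R^n$ such that all the \emph{segments} $\C\cap S(\zeta_i,t\zeta_j)$, $i<j$, $t\ne0$, have order at most $L$.
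\end{enumerate}
This notion is modelled on lacunarity of finite order for directions \cite{PR}. The next result is proved in the Appendix.

\begin{prop}\label{order}
Let $\C$ be a cone such that $M_\C$ is bounded on some $s$-concave Banach function space. Then the compact cones contained in $\C$ have uniformly bounded order.
\end{prop}

\subsection{A Solyanik estimate}
Hagelstein and Parissis \cite{HP} proved that $|\{\MR\chi_U>1-\gamma\}|\le(1+C\gamma^{1/n})|U|$ for small $\gamma$. Applying this to $U=\bigcup R\setminus F$, we obtain for any family of axis-parallel rectangles $R$
\begin{equation}\label{sol}
|F\cap R|\le\gamma|R|\ \text{ for all }R\quad\Rightarrow\quad\Big|F\cap\bigcup R\Big|\le C\gamma^{1/n}\Big|\bigcup R\Big|.
\end{equation}

\section{A dyadic estimate}
For $b\in\Z^n$ and $a\in\Z$, let $b+a$ be obtained by adding $a$ to every coordinate. Fix a nonempty set $\Sigma\subset\Z^n$ closed under the coordinatewise maximum $\vee$ and under $b\mapsto b\pm1$. A product of dyadic intervals of lengths $2^{b_i}$ has \emph{shape} $b$. It is a \emph{$\Sigma$-rectangle} if $b\in\Sigma$. Constants in this section depend only on $n$.

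The next theorem raises the exponent $1/n$ in \eqref{sol} almost to $1$, at the price of testing on larger rectangles.

\begin{theorem}\label{dyadic}
Let $\K$ be a finite family of $\Sigma$-rectangles with union $\Omega$, and let $0<\lambda\le1/2$. Suppose that $F\subset\Omega$ and $|F\cap R|\le\lambda|R|$ for every $\Sigma$-rectangle $R$ containing a member of $\K$. Then
$$|F|\le C\lambda\log^n(1/\lambda)\,|\Omega|.$$
\end{theorem}

For $S\subset\{1,\dots,n\}$, let $E_b^S$ average over the dyadic intervals of length $2^{b_i}$ in the variables $x_i$, $i\in S$. We write $E_b$ when all variables are averaged. The operator $M^du=\sup_{S,b}E_b^S|u|$ is bounded on $L^2$. For $S\neq\emptyset$ put
$$D^S_{b,1}:=E^S_{b-1},\qquad D^S_{b,a}:=E^S_{b-a}-E^S_{b-a+1}\quad(a\ge2).$$
Fix $0<\eta<1$ and put $\ell=\log(e/\eta)$. Call a pair $(g,u)$ \emph{admissible on $K$} if $g=0$ off $K$, $u\ge\eta$ on $K$, and $M^du\le3$ a.e.\ on $\{g\ne0\}$.

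Our first lemma is a dual form of the Chang--Wilson--Wolff inequality \cite{CWW}.

\begin{lemma}\label{one}
Let $K$ be $\R^n$ or a dyadic rectangle of shape at least $b$, and let $(g,u)$ be admissible on $K$. Then each pair $(D^S_{b,a}g,E^S_{b-a+1}u)$ is admissible on $K$, and
$$\sum_{a\ge1}\int_K\frac{|D^S_{b,a}g|^2}{E^S_{b-a+1}u}\le C\ell\int_K\frac{g^2}u .$$
\end{lemma}

\begin{proof}
The function $D^S_{b,a}g$ lives on those cells of $E^S_{b-a+1}$ that meet $\{g\ne0\}$. On such a cell, $M^dE^S_{b-a+1}u$ is constant and is at most the value of $M^du$ at any point of the cell. This gives admissibility.

Freeze the variables outside $S$, and put $g_a=E^S_{b-a}g$, $u_a=E^S_{b-a}u$, $f_a=g_a/u_a$. Since $u_a\le2^nu_{a-1}$, the term $a=1$ is handled by the Cauchy--Schwarz inequality. For $a\ge2$,
$$g_a-g_{a-1}=u_a(f_a-f_{a-1})+f_{a-1}(u_a-u_{a-1}).$$
As $(f_a)$ is the martingale of $g/u$ for the measure $u\,dx$, the first term contributes at most $2^n\int g^2/u$.

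The second term vanishes on the cells $Q$ of level $a-1$ with $u_Q>3$. On the other cells put $\gamma_Q=\int_Q(u_a-u_{a-1})^2/u_{a-1}$. Define $\Psi$ on $[\eta,\infty)$ by $\Psi(\eta)=\Psi'(\eta)=0$ and $\Psi''(t)=t^{-1}\chi_{\{t\le3\cdot2^n\}}$. Then $0\le\Psi(t)\le C\ell t$ and $\gamma_Q\le C\int_Q(\Psi(u_a)-\Psi(u_{a-1}))$. By telescoping, $\sum_{Q'\subset Q}\gamma_{Q'}\le C\ell\,u(Q)$ for every cell $Q$. The Carleson embedding theorem for $u\,dx$ finishes the proof.
\end{proof}

For $c\in\Sigma$ define
$$\Delta_c:=E_c\prod_{c'\in\Sigma,\ c\le c'\le c+1,\ c'\ne c}(I-E_{c'}).$$
Each product Haar function $h$ has an index $\beta\in\Z^n$ such that $E_bh=h$ if $b\le\beta$ and $E_bh=0$ otherwise. Let $\pi$ be the largest element of $\Sigma$ below $\beta$. If $c\le\pi$ and $c\ne\pi$, then $c'=c\vee(\pi-a)$ occurs in the product for a suitable $a\ge0$. Hence $\Delta_ch=h$ for $c=\pi$, and $\Delta_ch=0$ otherwise. So the $\Delta_c$ are mutually orthogonal projections with sum $I$, and for $b\in\Sigma$,
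\begin{equation}\label{delta}
\Delta_cE_b=\begin{cases}\Delta_c,&b\le c,\\0,&b\not\le c,\end{cases}
\qquad |\Delta_cg|\le CE_{c+1}|g|.
\end{equation}

For $T\subset\{1,\dots,n\}$ write $b\preceq_Tc$ if $b_i\le c_i$ for all $i\notin T$. Let $b,c\in\Sigma$ satisfy $b_T\le c_T+1$. Then $b\preceq_Tc$ fails if and only if there are $a\ge1$ and a nonempty set $S$ disjoint from $T$ such that
\begin{equation}\label{exit}
c_S=b_S-a,\qquad b-a+1\preceq_{T\cup S}c .
\end{equation}
The pair $(a,S)$ is unique: $a=\max_{i\notin T}(b_i-c_i)$, and $S$ is the set where this maximum is attained. Moreover, \eqref{exit} implies
\begin{equation}\label{cancel}
\Delta_c=\Delta_cD^S_{b,a}.
\end{equation}
Indeed, $\Delta_cE^S_{b-a}=\Delta_c$. If $a\ge2$, then $c'=c\vee(b-a+1)\in\Sigma$ is obtained from $c$ by adding $1$ to the coordinates in $S$, so $\Delta_cE^S_{b-a+1}=\Delta_cE_{c'}=0$.

\begin{lemma}\label{many}
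Let $Z\subset\Sigma$ be a finite set on which $c_T$ is constant.
\begin{enumerate}
\item[(i)] If $(g,u)$ is admissible on $\R^n$, then
$$\sum_{c\in Z}\int\frac{|\Delta_cg|^2}{E_{c+1}u}\le C\ell^{n-|T|}\int\frac{g^2}u.$$
\item[(ii)] Let $K$ range over finitely many dyadic rectangles. Suppose that $(g_K,u_K)$ is admissible on $K$, that $(g_K,u)$ is admissible on $\R^n$, and that $u_K\ge0$, $\sum_Ku_K\le u$. Let $b^K\in\Sigma$ be at most the shape of $K$, with $b^K_T\le c_T+1$ for $c\in Z$. Then
$$\sum_{c\in Z}\int\frac1{E_{c+1}u}\Big|\Delta_c\sum_{K:\,b^K\preceq_Tc}g_K\Big|^2\le C\ell^{n-|T|}\sum_K\int_K\frac{g_K^2}{u_K}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts are proved by downward induction on $|T|$.

(i) Let $b\in\Sigma$ be the coordinatewise maximum of $Z$. The term $c=b$, if present, is at most $C\int g^2/u$ by \eqref{delta} and Cauchy--Schwarz. There are no other terms when $|T|=n$. Every other $c$ satisfies \eqref{exit} for one pair $(a,S)$. For fixed $(a,S)$ the coordinates $c_{T\cup S}$ are constant. We may replace $g$ by $D^S_{b,a}g$, by \eqref{cancel}, and $u$ by $E^S_{b-a+1}u$, which does not change $E_{c+1}u$. Now apply the induction hypothesis and sum over $(a,S)$ by Lemma \ref{one}.

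(ii) By \eqref{exit} and \eqref{cancel},
$$\Delta_c\sum_{K:\,b^K\preceq_Tc}g_K=\Delta_c\sum_Kg_K-\sum_S\Delta_c\sum_{(K,a)}D^S_{b^K,a}g_K,$$
where the last sum is over the pairs with $c_S=b^K_S-a$ and $b^K-a+1\preceq_{T\cup S}c$. The first term is controlled by (i), since $(\sum g_K)^2/u\le\sum g_K^2/u_K$. It is the only term when $|T|=n$.

Fix $S$ and the value of $c_S$. Then $a$ is determined by $K$, and we have the situation of (ii) for $T\cup S$, with the data
$$D^S_{b^K,a}g_K,\qquad E^S_{c+1}u_K,\qquad E^S_{c+1}u,\qquad b^K-a+1.$$
Apply the induction hypothesis and sum over the values of $c_S$. Each pair $(K,a)$ occurs at most once, so Lemma \ref{one}, applied inside each $K$, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dyadic}]
We begin with a selection in the manner of C\'ordoba and Fefferman \cite{CF}. Go through $\K$ in any order, and select $K$ if more than $\lambda^n|K|$ of it is not covered by the rectangles selected earlier. Let $U$ be the union of the selected rectangles and $N$ the sum of their characteristic functions. By \eqref{sol}, $|\Omega\setminus U|\le C\lambda|\Omega|$. The newly covered parts are disjoint, so $\int Nf\le\lambda^{-n}\int_\Omega M^df$ for $f\ge0$. Hence $\|N\|_2\le C\lambda^{-n}|\Omega|^{1/2}$.

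Put $\eta=\lambda^{n+2}$. The set $Y=\{M^d(\eta N)>\lambda\}$ has measure at most $C\lambda^2|\Omega|$. It therefore suffices to estimate $F'=(F\cap U)\setminus Y$.

Partition $F'$ into sets $F_K\subset K$, with $K$ selected. Let $b^K$ be the shape of $K$, and put
$$g_K=\chi_{F_K},\quad u_K=\chi_{F_K}+\eta\chi_K,\quad u=\chi_F+\eta N+\lambda,\quad h=\sum_KE_{b^K}g_K.$$
Lemma \ref{many}(ii) applies with $T=\emptyset$ and any finite $Z$. By \eqref{delta}, $\Delta_ch=\Delta_c\sum_{b^K\le c}g_K$. This function lives on rectangles of shape $c+1$ that meet $F'$ and contain a member of $\K$. On them $E_{c+1}u\le3\lambda$. Thus
$$\|h\|_2^2=\sum_c\|\Delta_ch\|_2^2\le C\lambda\ell^n|F'|.$$
Since $|F'|=\int_\Omega h\le\|h\|_2|\Omega|^{1/2}$, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{weights}}
Until \S\ref{end}, $\C$ is a compact cone of order at most $L$. Constants may depend on $n$, $L$, the exponents and the $A_p$ constant of the weight, but not otherwise on $\C$.

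Lemma \ref{unw} and Propositions \ref{solyanik} and \ref{key} are proved by induction on $L$. The empty cone is trivial, and in case (a) the estimates for the pieces simply add up. So we assume (b). After a linear change of variables, $\zeta_i=e_i$.

\subsection{Comparison with boxes}
Fix a radial Schwartz function $\Phi>0$ with $\widehat\Phi(\xi)=\varphi(|\xi|^2)$, where $\varphi\in C_c^\infty(\R)$ vanishes on $[1,\infty)$. Let $T_q$ be the operator with multiplier $\varphi(|\xi|_q^2)$. Then $M_\C f$ is comparable to $\sup_{q\in\C}T_q|f|$.

Given $q$, put $a_i=|e_i|_q$ and $y_i=a_i\xi_i$, so that $|\xi|_q^2=\sum c_{ij}y_iy_j$ with $c_{ii}=1$ and $|c_{ij}|\le1$. Let $\Gamma(q)$ be the set of pairs $i<j$ with $|c_{ij}|\ge\e_0$. Let $d(q)$ be the form obtained by deleting the corresponding terms. Then $\frac12|y|^2\le|\xi|_{d(q)}^2\le2|y|^2$. The \emph{box} of a body $K=x+\E_q$ is $R_K=x+\prod(-a_i,a_i)\supset K$. For $f\ge0$,
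\begin{equation}\label{box}
C^{-1}f_{R_K}\le T_{d(q)}f(z)\le C\MR f(z')\qquad(z,z'\in R_K).
\end{equation}

\begin{lemma}\label{compare}
There are segments $\C_\nu$ of $\C$ and Fourier multipliers $S_\nu$ such that
$$\Big\|\Big(\sum_\nu|S_\nu f|^2\Big)^{1/2}\Big\|_p\le C\|f\|_p\qquad(1<p<\infty)$$
and the following holds. Each $q\in\C$ has a set $I(q)$ of at most $C$ indices $\nu$, all with $q\in\C_\nu$, for which
$$|T_qf-T_{d(q)}f|\le C\sum_{\nu\in I(q)}G_\nu f,\qquad G_\nu f:=(M_{\C_\nu}+\MR)(S_\nu f).$$
\end{lemma}

\begin{proof}
For $(i,j)\in\Gamma(q)$ choose $k=k_{ij}\in\Z$ with $a_i\le2^ka_j<2a_i$. Then $q\in S(e_i,\pm2^ke_j)$. Let $B$ have multiplier $\beta(y)$, where $\beta\in C_c^\infty$ equals $1$ for $|y|\le2$. Since $T_{d(q)}B=T_{d(q)}$,
$$T_q-T_{d(q)}=T_q(I-B)+(T_q-T_{d(q)})B.$$
We use below that a multiplier which is a uniformly smooth bump function of $y$ is dominated by $C\MR$. This applies to $T_qB$.

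Let $\psi\in C_c^\infty(\R\setminus\{0\})$ equal $1$ for $\e_0\le|t|\le2/\e_0$, and let $\Psi_{ij}$ have multiplier $\psi(2^{k_{ij}}\xi_i/\xi_j)$. If none of these multipliers, $(i,j)\in\Gamma(q)$, equals $1$ at $\xi$, then $|c_{ij}y_iy_j|\le\e_0|y|^2$ for all $i\ne j$. Hence $|\xi|_q^2\ge|y|^2/2$ at such $\xi$. It follows that
$$T_q(I-B)\prod_{(i,j)\in\Gamma(q)}(I-\Psi_{ij})=0.$$
So $T_q(I-B)$ is a signed sum of the operators $T_q(I-B)\prod_{\Gamma}\Psi_{ij}$ over nonempty $\Gamma\subset\Gamma(q)$.

By the fundamental theorem of calculus, the multiplier of $(T_q-T_{d(q)})B$ is $\sum_{\Gamma(q)}y_iy_jm_{ij}(y)$, with uniformly smooth bumps $m_{ij}$. With $\chi(t)=t/(1+t^2)$ and $\theta=2^{k_{ij}}a_j/a_i\in[1,2)$,
$$y_iy_j=\chi(2^{k_{ij}}\xi_i/\xi_j)\,(\theta y_i^2+\theta^{-1}y_j^2).$$

Let $S_\nu$ run over the multipliers $\prod_\Gamma\psi(2^{k_{ij}}\xi_i/\xi_j)$ and $\chi(2^k\xi_i/\xi_j)$, for all choices of the indices. List each twice, once for each of the segments $\C\cap S(e_i,\pm2^ke_j)$ attached to its first pair. The pointwise bound follows. Every signed sum of the $S_\nu$ is a Marcinkiewicz multiplier with uniform constants, and Khintchine's inequality gives the square function bound.
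\end{proof}

The next step is Christ's bootstrap argument, as in \cite{C,PR}.

\begin{lemma}\label{unw}
For $1<p\le2$ we have $\|M_\C f\|_p\le C\|f\|_p$. In case (b), the function $Gf=(\sum_\nu(G_\nu f)^2)^{1/2}$ satisfies $\|Gf\|_p\le C\|f\|_p$.
\end{lemma}

\begin{proof}
The norm $H\ge1$ of $M_\C$ on $L^p$ is finite, since $\C$ is compact. The map $(g_\nu)\mapsto((M_{\C_\nu}+\MR)g_\nu)$ has norm at most $C$ on $L^p(\ell^p)$, by induction, and at most $CH$ on $L^p(\ell^\infty)$. Interpolation gives $\|Gf\|_p\le CH^{1-p/2}\|f\|_p$. Since $M_\C f\le C\MR f+CG|f|$, we get $H\le C+CH^{1-p/2}$. Thus $H\le C$.
\end{proof}

In particular, if $U$ occupies a fixed proportion of each body in a family, then their union has measure at most $C|U|$. We use this without comment.

\begin{lemma}\label{split}
Let $|U|<\infty$, $\lambda,\tau>0$ and $1<p\le2$. There is a set $Y$ with $|Y|\le C\tau^{-p}|U|$ and the following property. Every family $\K$ of bodies $K=x+\E_q\not\subset Y$ satisfying $|T_q\chi_U-T_{d(q)}\chi_U|\ge\lambda$ on $K$ splits into families $\K_\nu$ of bodies of $\C_\nu$ with
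$$\sum_\nu\Big|\bigcup\K_\nu\Big|\le C\tau^{2-p}\lambda^{-2}|U|.$$
For $p=2$ one may take $Y=\emptyset$.
\end{lemma}

\begin{proof}
By Lemma \ref{compare}, there is $c>0$ such that each $K$ has an index $\nu\in I(q)$ for which $\{G_\nu\chi_U\ge c\lambda\}$ occupies at least $2c|K|$ of $K$. Assign $K$ to this $\nu$. Let $Y=\{M_\C\chi_{\{G\chi_U>\tau\}}>c\}$. If $K\not\subset Y$, then
$$O_\nu=\{G_\nu\chi_U\ge c\lambda,\ G\chi_U\le\tau\}$$
occupies at least $c|K|$ of $K$. So $|\bigcup\K_\nu|\le C|O_\nu|$, and
$$\sum_\nu|O_\nu|\le C\lambda^{-2}\int_{\{G\chi_U\le\tau\}}(G\chi_U)^2\le C\tau^{2-p}\lambda^{-2}|U|.$$
For $p=2$ the restriction $G\chi_U\le\tau$ is not needed.
\end{proof}

Let $\K$ be a finite family of bodies with union $\Omega$, and put $\Omega^*=\{\MR\chi_\Omega>c_1\}$ with a small constant $c_1$. Then $|\Omega^*|\le C|\Omega|$. Call $K\in\K$ \emph{loose} if $R_K\not\subset\Omega^*$. On such a body $T_q\chi_\Omega$ is bounded below, while $T_{d(q)}\chi_\Omega\le Cc_1$ by \eqref{box}. Thus the loose bodies split into families $\K_\nu$, each belonging to one segment, with
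\begin{equation}\label{loose}
\sum_\nu\Big|\bigcup\K_\nu\Big|\le C|\Omega|.
\end{equation}

\subsection{Two distributional estimates}
\begin{prop}\label{solyanik}
There is $\kappa=\kappa(n,L)\in(0,1]$ with the following property. If $\K$ is a finite family of bodies with union $\Omega$, and $|F\cap2K|\le\alpha|K|$ for all $K\in\K$, then $|F\cap\Omega|\le C\alpha^\kappa|\Omega|$.
\end{prop}

\begin{proof}
We may assume that $\alpha$ is small. Put $\theta=\alpha^{1/(n+1)}$, and cover each $K=x+\E_q$ by finitely many bodies $K'=z+\theta\E_q$ with $z\in K$. Their union has measure at most $C|\Omega|$. Moreover $|F\cap2K'|\le\theta|K'|$, and $T_{\theta^2q}\chi_F\le C\theta$ on $K'$ by the decay of $\Phi$. After renaming, we may therefore assume also that $F\subset\Omega$ and $T_q\chi_F\le\alpha$ on each $K$.

Let $\kappa$ be the exponent for the segments, and put $\lambda=\alpha^{\kappa/4}$. By \eqref{loose} and induction, the loose bodies cover at most $C\alpha^\kappa|\Omega|$ of $F$. If $|F\cap R_K|>\lambda|R_K|$, then $T_{d(q)}\chi_F-T_q\chi_F\ge\lambda/C$ on $K$. By Lemma \ref{split} with $p=2$ and induction, such bodies cover at most $C\alpha^\kappa\lambda^{-2}|F|\le C\alpha^{\kappa/2}|\Omega|$ of $F$. By \eqref{sol}, the remaining bodies cover at most $C\lambda^{1/n}|\Omega^*|$ of $F$.
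\end{proof}

\begin{prop}\label{key}
Let $1<r<\infty$, $w\in A_r^\C$ and $\e>0$. If $\Omega$ is a finite union of bodies with $w_K\le1$, then
$$|\{x\in\Omega:w(x)>t\}|\le Ct^{-1+\e}|\Omega|\qquad(t\ge1).$$
\end{prop}

\begin{proof}
We may assume $\e<1$. Fix $t$. Let $\rho\le1$ be the supremum of $|\{w>t\}\cap\Omega|/|\Omega|$ over all such $\Omega$, and put $\Lambda=\rho t\le t$. We may assume that $\Lambda$ exceeds a large constant. Choose a family $\K$ with union $\Omega$ such that $F=\{w>t\}\cap\Omega$ satisfies $|F|\ge\rho|\Omega|/2$. Put
$$\beta=\min\Big(\frac18,\frac{\kappa(r'-1)}4\Big),\quad p=1+\e,\quad\lambda=\rho\Lambda^{-\beta},\quad\tau=\rho\Lambda^\beta.$$
Note that $1/t\le\lambda\le\tau$. Let $Y$ be given by Lemma \ref{split} for $U=F$. (The set $Y$ does not depend on the parameter $\lambda$ of that lemma.)

Call $K\in\K$ \emph{bad} if it lies in a body $K^*$ of $\C$ with $|F\cap R_{K^*}|>\lambda|R_{K^*}|$, and fix one such $K^*$. We divide $\K$ into five classes, and show that each covers at most
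\begin{equation}\label{goal}
Ct^{2\e}\Lambda^{-\beta}\rho|\Omega|
\end{equation}
of $F$. This gives $\Lambda\le Ct^{2\e/\beta}$. Since $\beta$ does not depend on $\e$, the proposition follows.

\emph{1. Loose bodies.} By \eqref{loose} and induction, they cover at most $Ct^{-1+\e}|\Omega|=Ct^\e\Lambda^{-1}\rho|\Omega|$ of $F$.

\emph{2. Bad bodies with $K^*\subset Y$.} Their union has measure at most $C\tau^{-p}|F|\le Ct^\e\Lambda^{-\beta}|\Omega|$. The definition of $\rho$ gives \eqref{goal}.

\emph{3. Bad bodies with $w_{K^*}>\Lambda^{1/2}$.} The bodies $K^*$ lie in $\{\MR\chi_F>\lambda\}$, whose measure is at most $C\lambda^{-p}|F|\le Ct^\e\Lambda^\beta|\Omega|$. The $A_r$ condition gives $|\{w\le2\}\cap2K^*|\le C\Lambda^{-(r'-1)/2}|K^*|$. By Proposition \ref{solyanik},
$$\Big|\{w\le2\}\cap\bigcup K^*\Big|\le Ct^\e\Lambda^{-\beta}|\Omega|.$$
This set occupies at least half of each $K$ in the class, because $w_K\le1$. So their union obeys the same bound, and the definition of $\rho$ again gives \eqref{goal}.

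\emph{4. The other bad bodies.} Let $K^*=x+\E_q$. On $K^*$, doubling gives
$$T_q\chi_F\le t^{-1}T_qw\le C\Lambda^{1/2}/t,$$
while $T_{d(q)}\chi_F\ge\lambda/C=\Lambda^{1-\beta}/(Ct)$. As $\Lambda$ is large, Lemma \ref{split} splits the bodies $K^*$ among the segments, with unions of total measure at most
$$C\tau^{2-p}\lambda^{-2}|F|\le Ct^\e\Lambda^{3\beta}|\Omega|.$$
Apply the induction hypothesis in each segment to $\Lambda^{-1/2}w$ at height $t\Lambda^{-1/2}$. These bodies cover at most $Ct^{2\e}\Lambda^{3\beta-1/2}\rho|\Omega|$ of $F$, which gives \eqref{goal}.

\emph{5. Bodies that are neither loose nor bad.} For $q\in\C$ define $b(q)\in\Z^n$ by $a_i\le2^{b_i(q)}<2a_i$. Let $\Sigma$ be the closure of $\{b(q):q\in\C\}$ under $\vee$. It is invariant under $b\mapsto b\pm1$. Each $c\in\Sigma$ is a maximum of $n$ generators. Adding the corresponding forms, we find $q_c\in\C$ with $|e_i|_{q_c}$ comparable to $2^{c_i}$ for all $i$.

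For each $K=x+\E_q$ in this class, take all dyadic rectangles of shape $b(q)$ that meet $K$. Their union has measure at most $C|\Omega^*|\le C|\Omega|$. Let $R$ be a rectangle of shape $c\in\Sigma$ containing one of them. For a suitable constant $C$, the body $K^*=x+\E_{C(q+q_c)}$ contains $K$, and its box contains $R$ and has comparable measure. Since $K$ is not bad, $|F\cap R|\le C\lambda|R|$. By Theorem \ref{dyadic}, this class covers at most $C\lambda\log^n(1/\lambda)|\Omega|\le Ct^\e\Lambda^{-\beta}\rho|\Omega|$ of $F$.
\end{proof}

\subsection{The weighted bound}
\begin{prop}\label{wb}
If $1<p<\infty$ and $w\in A_p^\C$, then $\|M_\C f\|_{L^p(w)}\le C\|f\|_{L^p(w)}$.
\end{prop}

\begin{proof}
Apply Proposition \ref{key} to a multiple of $w^{1+\delta}$, with $(1+\delta)(1-\e)>1$. We get $w(\Omega)\le C2^k|\Omega|$ for every union $\Omega$ of bodies with $w_K\le2^k$. Let $M_k$ be the maximal operator over the bodies with $2^{k-1}<w_K\le2^k$. Its level sets are such unions, so
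$$\|M_kg\|_{L^p(w)}^p\le C2^k\|M_kg\|_p^p.$$

Let $f_m$ be the restriction of $f$ to $\{2^{m-1}<w\le2^m\}$. In a body used by $M_k$, this set has density at most $C\gamma$, where $\gamma=2^{k-m}$ if $m\ge k$, and $\gamma=2^{-(k-m)(p'-1)(1+\delta)}$ if $m<k$. The second bound comes from the reverse H\"older inequality for $w^{1-p'}$. Choose $1<r<p$ with $p/r'>(p-1)/(1+\delta)$. By H\"older's inequality, $M_kf_m\le C\gamma^{1/r'}M_\C(|f_m|^r)^{1/r}$. Lemma \ref{unw}, which extends to exponents above $2$ by interpolation, now gives
$$\|M_kf_m\|_{L^p(w)}^p\le C2^{k-m}\gamma^{p/r'}\|f_m\|_{L^p(w)}^p\le C2^{-c|k-m|}\|f_m\|_{L^p(w)}^p$$
with $c>0$. Since $(M_\C f)^p\le\sum_k(\sum_mM_kf_m)^p$, Young's inequality for sequences completes the proof.
\end{proof}

\subsection{Conclusion}\label{end}
Suppose that $M_\B$ is bounded on some $s$-concave space, and let $\C$ be the cone of Lemma \ref{cone}. By Proposition \ref{order}, its finitely generated subcones have bounded order. By Proposition \ref{wb} and monotone convergence,
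\begin{equation}\label{all}
M_\B\text{ is bounded on }L^p(w)\text{ for all }1<p<\infty\text{ and }w\in A_p^\B,
\end{equation}
with a norm controlled by $[w]_{A_p^\B}$.

If $\B$ is a density basis, we may take the space to be $L^r$ with $r$ large. This proves sufficiency in Theorem \ref{weights}. Conversely, let $M_\B$ be bounded on $L^p(w)$. The usual test functions give $w\in A_p^\B$. Since $L^p(w)$ is $p$-concave, \eqref{all} applies to the constant weight, so $\B$ is a density basis.\qed

\section{Proof of Theorem \ref{main}}
By \eqref{all}, it suffices to produce enough weights. Fix $r>s$, and put $p=r'$ and $A_Kf=f_K\chi_K$.

We first prove a vector-valued bound, by a max-stable variant of Maurey's use of stable random variables. Let $\xi_j$ be independent with $\mathbb P(\xi_j\le t)=\exp(-t^{-r})$. For $a_j\ge0$, the variable $\max_j\xi_ja_j$ has the law of $\xi_1(\sum a_j^r)^{1/r}$, and $\Ex\xi_1^s<\infty$. For finitely many $K_j\in\B$, \eqref{conc} gives
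\begin{align*}
\Ex\xi_1\Big\|\Big(\sum|A_{K_j}f_j|^r\Big)^{1/r}\Big\|_X&\le\Ex\big\|M_\B\big(\max_j\xi_j|f_j|\big)\big\|_X\\
&\le C\Big\|\Big(\sum|f_j|^r\Big)^{1/r}\Big\|_X .
\end{align*}
The operators $A_K$ are self-adjoint, so by duality
\begin{equation}\label{vec}
\Big\|\Big(\sum|A_{K_j}g_j|^p\Big)^{1/p}\Big\|_{X'}\le C\Big\|\Big(\sum|g_j|^p\Big)^{1/p}\Big\|_{X'} .
\end{equation}

Since $M\le CM_\B$, the Rubio de Francia algorithm gives each $h\in X$ a classical $A_1$ majorant with uniform constant and norm at most $2\|h\|_X$. Its reverse H\"older inequality shows that $\|\chi_U\|_{X'}\le C_B|U|^\delta$ for subsets $U$ of a ball $B$. Hence the closure $Y$ of $L_c^\infty$ in $X'$ is order continuous.

The space $X'$ is $p$-convex, and after renorming its convexity constant is one \cite[\S1.d]{LT}. Then $Y^p=\{u:|u|^{1/p}\in Y\}$, with norm $\||u|^{1/p}\|^p$, is an order continuous Banach lattice. Its positive functionals of norm at most one form a convex weak$^*$ compact set $V$ of functions.

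We now follow Rubio de Francia's factorization argument \cite[Ch.~VI]{GR}. Given $v\in V$, \eqref{vec} shows that for $g_j\in L_c^\infty$,
$$\sum_j\int|A_{K_j}g_j|^pv\le C\max_{v'\in V}\sum_j\int|g_j|^pv'.$$
By the minimax theorem, a single $v'\in V$ satisfies $\int|A_Kg|^pv\le C\int|g|^pv'$ for all $K\in\B$ and $g\in L_c^\infty$. Starting from a nonzero $v_0\in V$, put $v_{m+1}=v_m'$ and $w=\sum_{m\ge0}2^{-m}v_m\in2V$. Then $\int|A_Kg|^pw\le2C\int|g|^pw$. This forces $w>0$ a.e.\ and $[w]_{A_p^\B}\le2C$.

Let $g\in L_c^\infty$ be nonzero and let $B$ be a ball. Choose $v_0$ to norm $(\chi_BM_\B g)^p\in Y^p$. By \eqref{all},
$$\|\chi_BM_\B g\|_{X'}^p\le C\int(M_\B g)^pw\le C\int|g|^pw\le C\|g\|_{X'}^p .$$
The Fatou property of $X'$ removes the restrictions on $B$ and $g$.\qed

\section{Some applications}
\subsection{Directional maximal operators}
Let $\Theta$ be a countable set of unit vectors spanning $\R^n$. Put
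$$M_\omega f(x)=\sup_{t>0}\frac1{2t}\int_{-t}^t|f(x+u\omega)|\,du,\qquad M_\Theta=\sup_{\omega\in\Theta}M_\omega.$$
Let $\B$ consist of the translates of the sets $[-t,t]\omega+B(0,\rho)$, with $\omega\in\Theta$ and $t,\rho>0$. Then $M_\Theta f\le CM_\B f\le CM_\Theta^{n+1}f$ a.e., so Theorem \ref{main} holds for $M_\Theta$.

Each average over a set of $\B$ is dominated by a product of $n+1$ operators $M_\omega$. So Theorem \ref{weights} gives the following. If $M_\Theta$ is bounded on some $L^r$, $r<\infty$, then it is bounded on $L^p(w)$, $1<p<\infty$, if and only if the single operators $M_\omega$, $\omega\in\Theta$, are uniformly bounded on $L^p(w)$.

\subsection{Variable Lebesgue spaces}
Let $1<p_-\le p_+<\infty$, and let $w$ be any weight. Both $L_w^{p(\cdot)}$ and its associate $L_{w^{-1}}^{p'(\cdot)}$ are $s$-concave for some $s<\infty$. Hence, for every convex basis, $M_\B$ is bounded on one of them if and only if it is bounded on the other. For cubes this was obtained in \cite{L}.

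\subsection{Extrapolation}
Let $M_\B$ be bounded on an $s$-concave space $X$, and let $1<p<\infty$. Suppose that nonnegative $f,F$ satisfy $\|F\|_{L^p(w)}\le C\|f\|_{L^p(w)}$ for all $w\in A_p^\B$, with $C$ controlled by $[w]_{A_p^\B}$. Then $\|F\|_X\le C\|f\|_X$.

Indeed, let $0\le g\in X'$. By Theorem \ref{main}, the Rubio de Francia algorithm gives majorants $u\ge f$ in $X$ and $v\ge g$ in $X'$ of comparable norms, with $M_\B u\le Cu$ and $M_\B v\le Cv$. Then $u^{1-p}v\in A_p^\B$, and H\"older's inequality gives $\int Fg\le C\int uv$. In particular, by \eqref{all},
$$\Big\|\Big(\sum_j(M_\B f_j)^p\Big)^{1/p}\Big\|_X\le C\Big\|\Big(\sum_j|f_j|^p\Big)^{1/p}\Big\|_X\qquad(1<p<\infty).$$

\section{Appendix}
We prove Proposition \ref{order} by means of two ranks, both related to the splitting number in \cite{B}. Fix $\zeta\ne0$. A \emph{split} is a pair of sets
\begin{align*}
H^0&=\{q:|\eta|_q\le3|\zeta|_q,\ q(\zeta,\eta)\le0\},\\
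H^1&=\{q:|\eta|_q\le3|\zeta|_q,\ q(\zeta,\eta)\ge\e_0|\zeta|_q^2\}
\end{align*}
with $\eta\in\R^n$. The empty set has rank $0$, and every other set $\F$ of forms has rank at least $1$. We put $\rk_\zeta\F\ge N+1$ if, for some split, both $\F\cap H^0$ and $\F\cap H^1$ have rank at least $N\ge1$.

The rank is monotone. If it is finite and positive, one side of every split has smaller rank. Hence, by induction, $\rk_\zeta(\F\cup\G)\le\rk_\zeta\F+\rk_\zeta\G$. For $0<\delta<1/2$, define $\rk_\zeta^\delta$ in the same way, using instead the pairs
$$\{q:|\xi+\sigma\zeta|_q\le\delta|\zeta|_q\},\quad\sigma=0,1,\qquad\xi\in\R^n.$$
Proposition \ref{order} follows from the next three lemmas.

\begin{lemma}
If $\C$ is a compact cone and $\rk_\zeta\C\le N$ for all $\zeta$, then the order of $\C$ is bounded in terms of $n$ and $N$.
\end{lemma}

\begin{proof}
Suppose that $\zeta_1,\dots,\zeta_j$ are linearly independent, that all cones $\C\cap S(\zeta_i,t\zeta_k)$ with $i<k\le j$ and $t\neq0$ have order at most $a$, and that $\sum_{i\le j}\rk_{\zeta_i}\C\le\rho$. We claim that the order of $\C$ is at most some $L(j,a,\rho)$, depending also on $n$ and $N$. The case $j=1$ is the lemma. We use downward induction on $j$ and, for fixed $j$, induction on $\rho$. The cases $j=n$ and $\rho=0$ are trivial.

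Put $b=L(j,a,\rho-1)$. Let $U_i$ be the set of unit vectors $\eta$ such that $\C\cap S(\zeta_i,t\eta)$ has order greater than $b$ for some $t>0$. We show that $U_i$ and $-U_i$ are at positive distance. Otherwise there are arbitrarily close unit vectors $\eta_1,\eta_2$ such that
$$\C\cap S(\zeta_i,t_1\eta_1)\quad\text{and}\quad\C\cap S(\zeta_i,-t_2\eta_2)$$
both have order greater than $b$. By symmetry we may assume $0<t_1\le t_2$. By compactness, we can arrange that $|\eta_1-\eta_2|_q\le\frac12\e_0|\eta_2|_q$ for all $q\in\C$. Then the two cones lie on opposite sides of the split given by $t_1\eta_1$. One of them has smaller $\zeta_i$-rank than $\C$, hence order at most $b$. This is a contradiction.

Apply the Borsuk--Ulam theorem to the $j\le n-1$ odd functions $\operatorname{dist}(\eta,U_i)-\operatorname{dist}(\eta,-U_i)$, omitting empty $U_i$. It gives a unit vector $\zeta_{j+1}$ outside all the sets $\pm U_i$. Thus all cones $\C\cap S(\zeta_i,t\zeta_k)$ with $i<k\le j+1$ have order at most $a'=\max(a,b)$. If $\zeta_1,\dots,\zeta_{j+1}$ are independent, then $\C$ has order at most $L(j+1,a',nN)$.

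Otherwise some nonzero multiples $v_i$ of distinct vectors among them have sum zero. Given $q$, let $v_h$ be the longest for $|\cdot|_q$. Then $|q(v_h,v_i)|\ge|v_h|_q^2/n$ for some $i\ne h$. So $q$ lies in $S(v_l,\pm2^kv_m)$ for some $l<m$ and $|k|\le n$. By (a), $\C$ has order at most $a'+1$.
\end{proof}

\begin{lemma}
If $\C$ is a cone and $\sup_\zeta\rk_\zeta\C=\infty$, then $\sup_\zeta\rk_\zeta^\delta\C=\infty$ for every $\delta$.
\end{lemma}

\begin{proof}
An \emph{$(r,c)$-system} consists of a vector $\zeta$, a linear map $z:\R^r\to\R^n$ and a set $\F\subset\C$ such that
$$|\zeta|_q=1,\qquad c|a|\le|z(a)|_q\le|a|/c\qquad(q\in\F,\ a\in\R^r).$$
There are $(1,1)$-systems with $\rk_\zeta\F$ arbitrarily large. Let $r\le n$ be maximal such that, for some $c$, there are $(r,c)$-systems of arbitrarily large rank. Fix this $c\le1$. By subadditivity, we may assume that $q(\zeta,z(a))$ varies over $q\in\F$ by at most $\e_0c|a|/12$, for every $a$.

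Put $\beta=\delta\e_0c^2/20$, and let $\mathcal N$ be a finite $c\beta$-net in the ball $\{|a|\le3/c\}$. Given $\eta$, consider the forms $q\in\F$ for which $|\eta|_q\le3$ and the $q$-distance from $\eta$ to the range of $z$ exceeds $\beta$. Adjoining $\eta$ to $z$ makes them an $(r+1,c')$-system, with $c'=c'(c,\beta)$. By maximality, their rank is bounded independently of the system and of $\eta$. Every other $q\in\F$ with $|\eta|_q\le3$ satisfies $|\eta-z(a)|_q\le2\beta$ for some $a\in\mathcal N$.

Hence for each $k\ge1$ there is $k'$ such that any $\G\subset\F$ of rank at least $k'$ contains sets $\G^0,\G^1$ of rank at least $k$ with the following property. They lie on the two sides of the split given by some $\eta$, and $|\eta-z(a^\sigma)|_q\le2\beta$ on $\G^\sigma$ for some $a^\sigma\in\mathcal N$. Taking $q^\sigma\in\G^\sigma$, we get
$$\e_0\le q^1(\zeta,\eta)-q^0(\zeta,\eta)\le4\beta+|a^1-a^0|/c+\e_0/4.$$
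So $\zeta'=z(a^0-a^1)$ satisfies $|\zeta'|_q\ge c^2\e_0/2$ on $\F$. With $\xi=\eta-z(a^0)$, it follows that $|\xi+\sigma\zeta'|_q\le\delta|\zeta'|_q$ on $\G^\sigma$.

Let $P(\G)$ be the sum of $\rk^\delta_{\zeta'}\G$ over the nonzero vectors $\zeta'=z(a-a')$ with $a,a'\in\mathcal N$. We have shown that $P(\G)\ge1+\min_\sigma P(\G^\sigma)$. Thus $P(\F)$ tends to infinity with $\rk_\zeta\F$. It has at most $|\mathcal N|^2$ terms, and the lemma follows.
\end{proof}

The last lemma is a periodic version of the percolation construction of Bateman and Katz \cite{BK}.

\begin{lemma}
If $\sup_\zeta\rk_\zeta^\delta\C=\infty$ for every $\delta$, then $M_\C$ is unbounded on every $s$-concave Banach function space $X$.
\end{lemma}

\begin{proof}
Fix a large $N$ and put $\delta=2^{-N-2}/N$. There are $\zeta$, vectors $\xi_v$ indexed by the binary words of length less than $N$, and forms $q_\omega\in\C$, $\omega\in\{0,1\}^N$, such that
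$$|\zeta|_{q_\omega}=1,\qquad|\xi_v+\sigma\zeta|_{q_\omega}\le\delta\quad\text{if $\omega$ begins with $v\sigma$}.$$
After rescaling, all the ellipsoids $\E_{q_\omega}$ lie in the unit ball $B_1$.

Let $\theta$ and $\theta_v$ be independent and uniform in $\R/\Z$. Put $\tau(x)=\zeta\cdot x+\theta$ and $\phi_v(x)=\xi_v\cdot x+\theta_v$. Declare the edge from $v$ to $v\sigma$ \emph{open at $x$} if $\phi_v(x)+\sigma\tau(x)$ lies in the arc $[\sigma/2,(\sigma+1)/2)$. Let $G$ be the set of $x$ at which some path from the root to a leaf is open. Define $G^+$ likewise, with the arcs enlarged by $\delta$ at both ends. Then $\mathbb P(x\in G^+\setminus G)\le1/N$.

Fix $x$, condition on $\tau(x)$, and let $\mu$ be its distance to $\Z$. Independently, each vertex has $0$, $1$ or $2$ open edges below it, with probabilities $\mu$, $1-2\mu$ and $\mu$. The probability $p_k$ of reaching depth $k$ satisfies $p_{k+1}=p_k-\mu p_k^2$. Hence $\mu\le1/p_{k+1}-1/p_k\le2\mu$, and
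$$(1+2\mu N)^{-1}\le p_N\le(1+\mu N)^{-1}.$$
Let $U=G^+\cap\{x:\operatorname{dist}(\tau(x),\Z)\ge c_n\}$. Integrating over $\tau(x)$, we get
$$\mathbb P(x\in G)\ge\frac{\log N}N,\qquad\mathbb P(x\in U)\le\frac CN.$$
If the path to $\omega$ is open at $x$, then $x+\E_{q_\omega}\subset G^+$. On $\E_{q_\omega}$ the function $z\mapsto\zeta\cdot z$ is distributed like a coordinate on the unit ball. So for $c_n$ small, $U$ occupies at least half of $x+\E_{q_\omega}$.

Let $G^*$ and $U^*$ be the unions of $\lceil N/\log N\rceil$ independent copies of this construction. Then $\mathbb P(x\in G^*)\ge1/2$ and $\mathbb P(x\in U^*)\le C/\log N$ for all $x$. Also $\chi_{G^*\cap B_1}\le2M_\C\chi_{U^*\cap2B_1}$. If $M_\C$ were bounded on $X$, then $X$ would contain the characteristic functions of balls, and \eqref{conc} would give
$$\|\chi_{B_1}\|_X\le C\,\Ex\|\chi_{U^*\cap2B_1}\|_X\le C(\log N)^{-1/s}\|\chi_{2B_1}\|_X .$$
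This fails for large $N$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ADP} N. Accomazzo, F. Di Plinio and I. Parissis, \emph{Singular integrals along lacunary directions in $\R^n$}, Adv. Math. 380 (2021).
\bibitem{B} M. Bateman, \emph{Kakeya sets and directional maximal operators in the plane}, Duke Math. J. 147 (2009).
\bibitem{BK} M. Bateman and N. H. Katz, \emph{Kakeya sets in Cantor directions}, Math. Res. Lett. 15 (2008).
\bibitem{BF} H. Busemann and W. Feller, \emph{Zur Differentiation der Lebesgueschen Integrale}, Fund. Math. 22 (1934).
\bibitem{C} A. Carbery, \emph{Differentiation in lacunary directions and an extension of the Marcinkiewicz multiplier theorem}, Ann. Inst. Fourier 38 (1988).
\bibitem{CWW} S.-Y. A. Chang, J. M. Wilson and T. H. Wolff, \emph{Some weighted norm inequalities concerning the Schr\"odinger operators}, Comment. Math. Helv. 60 (1985).
\bibitem{CF} A. C\'ordoba and R. Fefferman, \emph{A geometric proof of the strong maximal theorem}, Ann. of Math. 102 (1975).
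\bibitem{F} R. Fefferman, \emph{Some weighted norm inequalities for C\'ordoba's maximal function}, Amer. J. Math. 106 (1984).
\bibitem{GR} J. Garc\'ia-Cuerva and J. L. Rubio de Francia, \emph{Weighted Norm Inequalities and Related Topics}, North-Holland, 1985.
\bibitem{HLP} P. Hagelstein, T. Luque and I. Parissis, \emph{Tauberian conditions, Muckenhoupt weights, and differentiation properties of weighted bases}, Trans. Amer. Math. Soc. 367 (2015).
\bibitem{HP} P. Hagelstein and I. Parissis, \emph{Solyanik estimates in harmonic analysis}, Springer Proc. Math. Stat. 108 (2014); arXiv:1310.3771.
\bibitem{HRS} P. Hagelstein, B. Radillo-Murguia and A. Stokolos, \emph{Probabilistic construction of Kakeya-type sets in $\R^2$ associated to separated sets of directions}, arXiv:2405.17674.
\bibitem{HS09} P. Hagelstein and A. Stokolos, \emph{Tauberian conditions for geometric maximal operators}, Trans. Amer. Math. Soc. 361 (2009).
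\bibitem{HS24} P. Hagelstein and A. Stokolos, \emph{$L^p(\R^2)$ bounds for geometric maximal operators associated to homothecy invariant convex bases}, Indiana Univ. Math. J. 73 (2024).
\bibitem{J} B. Jawerth, \emph{Weighted inequalities for maximal operators: linearization, localization and factorization}, Amer. J. Math. 108 (1986).
\bibitem{KLP} E. Kroc, J. Lee and M. Pramanik, \emph{Directional maximal operators in the plane}, arXiv:2608.23871.
\bibitem{KP} E. Kroc and M. Pramanik, \emph{Lacunarity, Kakeya-type sets and directional maximal operators}, arXiv:1404.6241.
\bibitem{L} A. K. Lerner, \emph{Dual boundedness of the maximal operator on concave Banach function spaces}, arXiv:2608.01140.
\bibitem{LT} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach Spaces II}, Springer, 1979.
\bibitem{M} B. Muckenhoupt, \emph{Weighted norm inequalities for the Hardy maximal function}, Trans. Amer. Math. Soc. 165 (1972).
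\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Differentiation in lacunary directions}, Proc. Nat. Acad. Sci. U.S.A. 75 (1978).
\bibitem{N} Z. Nieraeth, \emph{The Muckenhoupt condition}, arXiv:2405.20907.
\bibitem{PR} J. Parcet and K. M. Rogers, \emph{Directional maximal operators and lacunarity in higher dimensions}, Amer. J. Math. 137 (2015).
\bibitem{P} C. P\'erez, \emph{Weighted norm inequalities for general maximal operators}, Publ. Mat. 35 (1991).
\end{thebibliography}
\end{document}
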